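\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,textwidth=15cm,textheight=22.5cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{hyperref}

\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{definition}{Definition}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\title{Strands, Ribbons, and a Tight Lower Bound for\\ Triangulations of Point Sets with Small Hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every set of $n$ points in general position in the plane with $o(n)$ convex hull vertices has at least $4^{n-o(n)}$ triangulations. The base $4$ is best possible. The best published lower bound was $\Omega(2.631^n)$, even for sets with a triangular hull. It follows that sets with small hulls have exponentially more triangulations than the double circle, which is conjectured to have the fewest of all.

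The proof replaces triangulations by weighted graphs, whose degree vectors can be counted with Catalan numbers regardless of the geometry. A monotone process then turns degree vectors into triangulations with few collisions.
\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points in the plane in \emph{general position}, that is, with no three on a line. All graphs in this paper have straight edges. A \emph{triangulation} of $P$ is a maximal crossing-free graph with vertex set $P$, and $\tr(P)$ is the number of triangulations. Logarithms are natural.

\subparagraph{Triangulations.}

A convex $n$-gon has $C_{n-2}=\Theta(4^n n^{-3/2})$ triangulations, where $C_k$ is the $k$-th Catalan number. Other sets can have far more. The Koch chains of Rutschmann and Wettstein~\cite{RW} give $\Omega(9.08^n)$, while Sharir and Sheffer~\cite{SS} proved that no set has more than $30^n$.

There are also sets with far fewer. The \emph{double circle} is a convex $n/2$-gon with one further point just inside each side. It has $12^{n/2}\approx 3.464^n$ triangulations up to a polynomial factor~\cite{HN,BFGK}, and Aichholzer, Hurtado, and Noy~\cite{AHN} conjectured that this is the minimum. They proved a general lower bound of $\Omega(2.33^n)$. This was raised to $\Omega(2.43^n)$ by Sharir, Sheffer, and Welzl~\cite{SSW}, and to $\Omega(2.631^n)$ by Aichholzer et al.~\cite{AAHPSV}, who also verified the conjecture for $n\le 15$.

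Kupavskii, Volostnov, and Yarovikov~\cite{KVY} showed that convex position does give the minimum if interior points may be left unused. Their argument relies on that freedom, and the double circle shows that their bound fails without it.

\subparagraph{Small hulls.}

In the double circle, every interior point hides behind a hull edge of its own. It is natural to ask whether interior points can push the count exponentially below that of convex position when there are too few hull edges for this. McCabe and Seidel~\cite{MS} proved a lower bound of $\Omega(2.63^n)$ for hulls of constant size. In the other direction, the \emph{single chain} (see~\cite{AOSS}), a convex $(n-1)$-gon together with a point that sees all of its sides but one, has a triangular hull and $C_{n-3}$ triangulations. A similar gap is open for the number of all crossing-free graphs on sets with small hulls~\cite{CSSZ}. For triangulations, we close the gap.

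\begin{theorem}\label{thm:main}
There is an absolute constant $c$ with the following property. Let $P$ be a set of $n$ points in general position with $h$ hull vertices, and suppose that $t=n/h\ge 16$. Then,
\[
\tr(P)\ \ge\ 4^n\exp\Big(-c\,n\,\frac{(\log\log t)^2}{\log t}\Big).
\]
\end{theorem}

\begin{corollary}\label{cor:tight}
Let $3\le h=o(n)$. The smallest number of triangulations of a set of $n$ points in general position with $h$ hull vertices is $4^{n\pm o(n)}$.
\end{corollary}

\begin{corollary}\label{cor:dc}
There is a constant $\kappa>0$ such that every set of $n$ points in general position with at most $\kappa n$ hull vertices has at least $3.99^n$ triangulations. Hence, for large $n$, the double circle conjecture holds for all such sets, and every set minimizing $\tr$ has $\Omega(n)$ hull vertices.
\end{corollary}

We do not settle the double circle conjecture in full. When $h$ is a large fraction of $n$, Theorem~\ref{thm:main} says nothing, and we claim no new bound for that case.

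\subparagraph{Ribbons.}

Rutschmann and Wettstein study chains through partial triangulations, which are bounded by a fixed monotone path on one side and a variable one on the other. We need a version for arbitrary point sets in which both paths vary. Let $Q$ be a set in general position with distinct $x$-coordinates and distinct $y$-coordinates.

\begin{definition}
A \emph{ribbon} on $Q$ is a crossing-free graph with vertex set $Q$ in which every point but the leftmost has an edge to its left, every point but the rightmost has an edge to its right, and all bounded faces are triangles.
\end{definition}

A ribbon triangulates the region between two $x$-monotone paths, its \emph{upper} and \emph{lower path}, which may touch. We call an edge \emph{rising} or \emph{falling} according to the sign of its slope. A set of points is rising (falling) if all edges that it spans are. For $0<w\le m$, we put
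\[
\Lambda(w,m)=w\log(em/w).
\]
A set of size $O(m)$ has $e^{O(\Lambda(w,m))}$ subsets of size $O(w)$. The function $\Lambda$ increases with $w$, and by concavity $\sum_i\Lambda(w_i,m_i)\le\Lambda(\sum_i w_i,\sum_i m_i)$.

\begin{theorem}\label{thm:ribbons}
Let $Q$ have $m$ points, and let $w$ be the size of its largest falling subset. Then, $Q$ has at least $4^m e^{-O(\Lambda(w,m))}$ ribbons with at most $w$ falling edges on the upper path and at most $w$ on the lower path.
\end{theorem}

The restriction on the two paths is essential for us. It is what allows a ribbon to be recognized inside a larger triangulation. In Section~\ref{sec:glue}, we cut an arbitrary set into cells to which Theorem~\ref{thm:ribbons} or its mirror image applies, and we glue their ribbons together.

\subparagraph{Strands.}

Theorem~\ref{thm:ribbons} is proved in Sections~\ref{sec:strands} and~\ref{sec:count}. We prescribe for each point how many strands arrive from the left and how many leave to the right. We also give each point a sign. Strands are then moved across each point, in the direction given by its sign, until they begin to catch on it or to slope the wrong way. For each of the $2^m$ sign vectors, this yields about $4^m$ graphs with about $2m$ edges. We complete these graphs to ribbons, and show that each ribbon arises only about $2^m$ times.

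Several ingredients come from earlier work. Pulling a monotone path taut between prescribed sides of the points is the central device of~\cite{KVY}. Our count of degree vectors is the Catalan volume of a root polytope, as in~\cite{GGP,Po}. Inserting an edge at a reflex angle, and bounding the number of ways to undo this, are standard in the comparison of triangulations with pseudo-triangulations~\cite{RRSS,RSS}. The first step in Section~\ref{sec:build} is the regularization of Lee and Preparata~\cite{LP}. We prove the forms of these ideas that we use.

\section{Structural Properties of Strands}\label{sec:strands}

Fix $Q$, $m$, and $w$ as in Theorem~\ref{thm:ribbons}. If $w\ge m/2$, then any one triangulation of $Q$ proves the theorem, so we assume $w<m/2$. Dilworth's theorem~\cite{Di} says that a finite poset whose largest antichain has size $w$ is a union of $w$ disjoint chains. We may therefore partition $Q$ into rising sets $Q_1,\dots,Q_w$, of sizes $k_1,\dots,k_w$. The leftmost point of each $Q_j$ is called \emph{first}, the rightmost is called \emph{last}, and the other points are \emph{regular}. We put
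\[
K=2m,\qquad L=6m^2,\qquad \Pi=\prod_{j=1}^w C_{k_j-2}\quad(\text{with } C_{-1}=1).
\]
Since $C_{k-2}=\Omega(4^k/k^2)$ and $\prod_j k_j\le(m/w)^w$, we have
\begin{equation}\label{eq:Pi}
\Pi\ge 4^m e^{-O(\Lambda(w,m))}.
\end{equation}

\subsection{Degree Vectors}

Give a \emph{left stub} to each point that is not first, and a \emph{right stub} to each point that is not last. Let $E$ be the set of rising edges whose left endpoint has a right stub and whose right endpoint has a left stub. Thus, $E$ is also the edge set of a bipartite graph on the stubs. A \emph{basis} is a spanning forest of this graph, and $d$ is the number of edges in a basis. Each edge has an incidence vector, indexed by the stubs. A set of these vectors is linearly independent exactly if the edges form a forest, and an integer vector in their span is an integer combination of the vectors of any basis.

A multiset of $M$ edges from $E$ has a \emph{degree vector} of \emph{mass} $M$. Its entries $\ell_p$ and $r_p$ count the edges at the left and the right stub of $p$. We write $\ell_p=0$ or $r_p=0$ for a missing stub. A degree vector is \emph{large} if its entry at every stub is at least $L$.

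\begin{lemma}\label{lem:supply}
We have $d\ge 2m-3w$. As $M\to\infty$, there are at least $(\Pi-o(1))M^{d-1}/(d-1)!$ large degree vectors of mass $M$.
\end{lemma}

\begin{proof}
Let $k_j\ge2$, and number the points of $Q_j$ from left to right. A triangulation of a convex $k_j$-gon with these labels gives $2k_j-3$ edges of $E$, no two of which have interleaving labels. A multiset of pairwise non-interleaving edges is determined by its degree vector, by matching the edge ends like parentheses. So these $2k_j-3$ edges are independent, and they form a spanning tree on the $2k_j-2$ stubs of $Q_j$.

Choose such a tree for every $j$, which can be done in $\Pi$ ways. One fixed set $F_0\subseteq E$ extends each of these choices to a basis. In particular, $d\ge 2m-3w$. Give the $d$ edges multiplicities that are at least $L$ and sum to $M$. The resulting degree vector is large, and it determines all choices made. Indeed, $F_0$ is a forest on the sets $Q_j$, so the sums $\sum_{p\in Q_j}(r_p-\ell_p)$ determine the multiplicities on $F_0$. What is left of the degree vector determines the multiset of edges inside each $Q_j$.
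\end{proof}

\subsection{States and Taut Paths}

Fix a large degree vector. In any multiset of edges that realizes it, the number of edges whose $x$-range contains $p$ in its interior is the same number $N_p$. We now forget the edges and think of a bundle of \emph{strands} running from left to right. There are $N_p+\ell_p$ strands just left of $p$ and $N_p+r_p$ just right of it. On each side we number them from the bottom, starting at $1$.

\begin{definition}
A \emph{state} is a vector $b$ of integers with $0\le b_p\le N_p$ for all $p\in Q$. At each point $p$, the lowest $b_p$ strands pass below $p$. The next $\ell_p$ strands end at $p$, and $r_p$ new strands start in their place. The remaining strands pass above $p$.
\end{definition}

A state gives every strand a start, an end, and a side for each point in between. We draw the strand as the shortest $x$-monotone polygonal path that lies weakly on the prescribed side of each of these points. This path is \emph{taut}: each of its bends is either a concave bend at a point that it passes above, or a convex bend at a point that it passes below. We regard paths as functions of $x$.

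\begin{lemma}\label{lem:compare}
Let $f$ and $g$ be taut paths over an interval $I$, with $f\le g$ at both ends. Suppose that, in the interior of $I$, the path $g$ passes above every point that $f$ passes above. Then, $f\le g$ on $I$.
\end{lemma}

\begin{proof}
Otherwise, consider the leftmost maximum of $f-g$. There, $f$ has a concave bend or $g$ has a convex bend. In the first case, $f$ touches a point that both paths pass above. In the second, $g$ touches a point that both pass below. Either way $f\le g$ at the maximum, a contradiction.
\end{proof}

It follows that the side conditions determine a unique taut path. It also follows that two strands keep their vertical order wherever both are present. Hence, the union of all strands is a crossing-free graph on $Q$, which we denote by $H$.

Take strand number $i$ just right of $p$, and follow it to its end. Consider the taut path that starts at $p$ and has the same end and the same side conditions from there on. Let $\rho_p(i)$ be the height that its first edge gains per unit of horizontal distance. Define $\lambda_p(i)$ in the same way for strand number $i$ just left of $p$, walking to the left. Thus, a falling edge at $p$ has $\rho_p<0$ on the right and $\lambda_p>0$ on the left.

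\begin{lemma}\label{lem:monotone}
The values $\lambda_p(i)$ and $\rho_p(i)$ do not depend on $b_p$. They are non-decreasing in $i$, and non-increasing in $b_q$ for every $q\ne p$.
\end{lemma}

\begin{proof}
The first claim holds by definition. Order the three things that a strand can do at a point as follows: pass below, stop, pass above. If we decrease $i$ or increase $b_q$, then either the side conditions and the endpoint stay the same, or the first change, as seen from $p$, is downward in this order. Apply Lemma~\ref{lem:compare} between $p$ and the point of that first change.
\end{proof}

\subsection{Four Counters}

For every state and every point $p$, we define
\begin{align*}
\alpha_p&=\#\{\,i\le b_p : \lambda_p(i)+\rho_p(i)>0\,\},\\
\beta_p&=\#\{\,b_p<i\le N_p : \lambda_p(i+\ell_p)+\rho_p(i+r_p)<0\,\},\\
\gamma_p&=\#\{\,i\le b_p+\ell_p : \lambda_p(i)>0\,\},\\
\delta_p&=\#\{\,b_p<i\le N_p+r_p : \rho_p(i)<0\,\}.
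\end{align*}

\begin{lemma}\label{lem:counters}
The counters have the following properties.
\begin{enumerate}
\item[(a)] Raising $b_p$ by one increases $\alpha_p$ and $\gamma_p$ by $0$ or $1$, and decreases $\beta_p$ and $\delta_p$ by $0$ or $1$. For $q\ne p$, it does not increase $\alpha_q$ or $\gamma_q$, and it does not decrease $\beta_q$ or $\delta_q$.
\item[(b)] Among the strands that bend at $p$, exactly $\alpha_p$ pass below $p$ and exactly $\beta_p$ pass above. These numbers are not both positive. If $\alpha_p>0$, then $H$ has a reflex angle below $p$. If $\beta_p>0$, then it has one above $p$.
\item[(c)] Every strand counted by $\gamma_p$ or $\delta_p$ contains a falling edge. Every strand containing a falling edge is counted by some $\gamma_p$ and by some $\delta_q$.
\item[(d)] If $\delta_p>0$ and $\alpha_p>0$, then $\gamma_p\ge\ell_p+\alpha_p$. If $\gamma_p>0$, then every strand counted by $\beta_p$ is also counted by $\delta_p$.
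\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from Lemma~\ref{lem:monotone}.

For (b), a strand passing below $p$ bends there exactly if its two halves, each pulled taut from $p$, meet in a convex bend. This is the inequality defining $\alpha_p$. The case of $\beta_p$ is symmetric, and monotonicity in $i$ prevents both from being positive. If $\alpha_p>0$, then all edges at $p$ lie on or above the lowest strand that bends there, which leaves a reflex angle below.

For (c), a strand counted by $\delta_p$ is at least as high as $p$ at the $x$-coordinate of $p$. The taut path from $p$ that defines $\rho_p$ descends, so its lowest point is lower than $p$. That point is the end of the strand or a point that the strand passes below. Hence, the strand descends somewhere. Conversely, the first falling edge of a strand begins at a point $q$ that is its start or a concave bend, and so the strand is counted by $\delta_q$. The claims for $\gamma$ are symmetric, using the last falling edge.

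For (d), $\delta_p>0$ gives $\rho_p(i)<0$ for all $i\le b_p+1$. So every $i$ counted by $\alpha_p$ has $\lambda_p(i)>0$, and then so do the $\ell_p$ indices after $b_p$. Similarly, $\gamma_p>0$ gives $\lambda_p(i+\ell_p)>0$ for $i>b_p$, so every $i$ counted by $\beta_p$ has $\rho_p(i+r_p)<0$.
\end{proof}

\subsection{Equilibria}

We call a strand \emph{good} if it is a single rising edge.

\begin{proposition}\label{prop:equilibrium}
For every large degree vector and every $\eps\in\{+,-\}^Q$, there is a state in which fewer than $L$ strands are not good, $\gamma_p\le K$ for all $p$, and every regular point $p$ with $0<b_p<N_p$ is of one of three kinds:
\begin{itemize}
\item \emph{capped}: $\gamma_p=K$, and moreover $\delta_p\ge1$ if $\eps_p=-$;
\item \emph{reflex}: $\gamma_p<K$ and $\delta_p\le1$, with $\alpha_p\ge1$ if $\eps_p=+$ and $\beta_p\ge1$ if $\eps_p=-$;
\item \emph{hanging}: $\gamma_p<K$, $\eps_p=-$, $\alpha_p=\beta_p=0$, and $\delta_p=1$.
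\end{itemize}
\end{proposition}

We call such a state an \emph{equilibrium}.

\begin{proof}
Among all multisets of edges from $E$ with the given degree vector, take one of minimum total length. It is crossing-free. Indeed, if $pq$ and $p'q'$ cross, with left endpoints $p$ and $p'$, then $pq'$ and $p'q$ are also rising, use the same stubs, and are shorter in total. This multiset defines a state in which all strands are good. By Lemma~\ref{lem:counters}(b) and (c), all counters are zero. We modify this state in two phases, both finite. Letters in parentheses refer to Lemma~\ref{lem:counters}.

\emph{First phase.} While some point has $b_p>0$ and $\beta_p=\delta_p=0$, lower $b_p$ by one. By (a), all $\beta_p$ and $\delta_p$ stay at most $1$. At the end, every point satisfies
\begin{equation}\label{eq:stuck}
b_p=0\quad\text{or}\quad\beta_p+\delta_p\ge1.
\end{equation}
By (c), at most $m$ strands contain a falling edge, and so $\gamma_p\le m$ for all $p$. Note also that \eqref{eq:stuck} implies $\alpha_p\le\gamma_p$. For if $\alpha_p>0$, then $b_p>0$ and $\beta_p=0$, hence $\delta_p>0$, and (d) applies.

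\emph{Second phase.} As long as possible, raise some $b_p<N_p$ by one, provided that afterwards $\gamma_p\le K$ and
\[
\alpha_p\le1\ \text{ if }\eps_p=+,\qquad\qquad \beta_p+\delta_p\ge1\ \text{ if }\eps_p=-.
\]
By (a), we keep $\gamma_p\le K$ at all points, and we keep \eqref{eq:stuck} at all points with $\eps_p=-$. We also keep $\alpha_p\le K$. For $\eps_p=-$, this follows from \eqref{eq:stuck}. For $\eps_p=+$, the counter starts at most at $m$ and is never raised to a value above $1$. When the phase ends, every point with $b_p<N_p$ and $\gamma_p<K$ satisfies
\begin{equation}\label{eq:end}
\alpha_p\ge1\ \text{ if }\eps_p=+,\qquad\qquad \beta_p\le1\text{ and }\delta_p\le1\ \text{ if }\eps_p=-.
\end{equation}

By (c), at most $mK$ strands now contain a falling edge. At most $mK$ strands have a convex bend. Consider the strands with a concave bend at $p$. There are none if $b_p=N_p$. If $\gamma_p=K$, they contain a falling edge, by (d) and (c). Otherwise there is at most one, by \eqref{eq:end} and (b). In total, at most $2mK+m<L$ strands are not good.

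Finally, let $p$ be regular with $0<b_p<N_p$. Since $\ell_p>K\ge\gamma_p$, part (d) shows that $\alpha_p$ and $\delta_p$ are not both positive. If $\gamma_p=K$ and $\eps_p=-$, then \eqref{eq:stuck} and (d) give $\delta_p\ge1$. If $\gamma_p<K$, then \eqref{eq:stuck} and \eqref{eq:end} show that $p$ is reflex or hanging.
\end{proof}

\begin{definition}
A pair $(G,\eps)$ of a basis and a sign vector is \emph{admissible} if, for some large degree vector, there is an equilibrium for $\eps$ in which every edge of $G$ occurs as a good strand.
\end{definition}

\begin{lemma}\label{lem:admissible}
There are at least $2^m\Pi$ admissible pairs.
\end{lemma}

\begin{proof}
Fix $\eps$ and let $M\to\infty$. Constants in this proof may depend on $Q$. For each large degree vector $D$ of mass $M$, choose an equilibrium. Its good strands have a degree vector $D'$ at bounded distance from $D$. By Carath\'eodory's theorem, $D'$ is a non-negative combination of a linearly independent set $G$ of edges that occur as good strands.

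If $|G|<d$, then $D$ is at bounded distance from one of finitely many subspaces of dimension less than $d$. This accounts for only $o(M^{d-1})$ vectors of mass $M$. If $|G|=d$, then $(G,\eps)$ is admissible. In this case $D$ is an integer combination of $G$, with coefficients that sum to $M$ and are bounded from below by a constant. So each such $G$ accounts for at most $(1+o(1))M^{d-1}/(d-1)!$ vectors. By Lemma~\ref{lem:supply}, at least $\Pi$ bases must occur.
\end{proof}

\section{Counting Ribbons}\label{sec:count}

We now turn every admissible pair into a ribbon, and then bound the number of pairs that give the same ribbon. We need two elementary facts about reflex angles.

\begin{lemma}\label{lem:diagonal}
Let $p$ be a reflex vertex of a simple polygon with vertices in general position. Then, there is a diagonal $pq$ such that, if $q$ is reflex, one of the two angles that the diagonal creates at $q$ is reflex.
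\end{lemma}

\begin{proof}
Choose a line through $p$ and no other vertex that has both polygon edges at $p$ on the same side. Its chord through $p$ cuts off a subpolygon on the other side. This subpolygon has a convex vertex $c$ other than the two ends of the chord. The shortest path from $p$ to $c$ stays in the subpolygon, and so it begins with a diagonal $pq$. Either $q=c$, or the path bends around the boundary at $q$ and leaves a reflex angle there.
\end{proof}

\begin{lemma}\label{lem:two}
Suppose that a vertex $p$ of a crossing-free graph has no reflex angle. Then, at most two edges at $p$ can each be deleted so that $p$ gets a reflex angle and still has edges on both its left and its right.
\end{lemma}

\begin{proof}
Deleting an edge creates a reflex angle only if the two angles next to it sum to more than $\pi$. Two such edges must therefore share an angle. Three such edges force $p$ to have degree three, and then one of them is the only edge on its side of $p$.
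\end{proof}

\subsection{From Equilibria to Ribbons}\label{sec:build}

For each admissible pair $(G,\eps)$, fix an equilibrium that witnesses it, and let $H\supseteq G$ be the union of its strands. Fewer than $L$ strands are not good. So every point that is not first has a rising edge on its left, and every point that is not last has a rising edge on its right.

\subparagraph{The two paths.}

From every point, draw vertical segments up and down until they meet an edge of $H$. This cuts the plane into trapezoids, some of them unbounded. If a point other than the leftmost has no edge on its left, join it to the point that defines the opposite vertical side of the trapezoid on its left. Do the same on the right. This adds at most $2w$ edges, which cross neither each other, nor $H$, nor a vertical segment.

The resulting graph has an upper and a lower path, and its bounded faces are simple polygons. A falling edge of the upper path must start at a last point, since otherwise a rising edge would leave the same point above it. Likewise, a falling edge of the lower path must end at a first point. So each path has at most $w$ falling edges.

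Let $B$ be the set of points on the two paths. It includes every point with $b_p=0$ or $b_p=N_p$. A \emph{core point} is a regular point that is neither in $B$ nor an endpoint of an added edge. At most $4w$ points are neither core points nor in $B$. Every core point is capped, reflex, or hanging.

\subparagraph{Own edges.}

We give every core point $p$ an incident \emph{own edge} $e_p$.

If $p$ is hanging, then the lowest strand starting at $p$ begins with a falling edge. We take this edge as $e_p$. It lies to the right of $p$.

If $p$ is capped, then the $K$ strands counted by $\gamma_p$ all end at $p$, because $\ell_p>K$. They arrive along falling edges, and since $K=2m$, one of these edges carries at least two of them. We take this edge as $e_p$. It lies to the left of $p$.

\begin{lemma}\label{lem:capped}
Let $p$ be a capped core point and $e_p=qp$. If $q$ is a core point, then it is capped.
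\end{lemma}

\begin{proof}
The strands on $qp$ start at $q$ or bend there. If one of them passed below $q$, with number $i\le b_q$, then $\rho_q(i)<0$ and $\lambda_q(i)+\rho_q(i)>0$. This would give $\lambda_q(i)>0$ and hence $\gamma_q>\ell_q>K$. So all of them are counted by $\delta_q$. Thus $\delta_q\ge2$, and $q$ is neither reflex nor hanging.
\end{proof}

In particular, the own edges chosen so far are distinct. They belong to $H$, and they are not in $G$ because they are falling.

Next, go through the reflex core points from left to right. Each of them has a reflex angle in a bounded face. Add diagonals at the current point $p$, by Lemma~\ref{lem:diagonal}, until it has no reflex angle. Let $e_p$ be the last diagonal added. Every other point with a reflex angle keeps one during this step. Just before $e_p$ is added, the reflex angle at $p$ contains the downward direction if $\eps_p=+$, and the upward direction if $\eps_p=-$.

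Finally, triangulate the remaining bounded faces arbitrarily. The result is a ribbon $R$ with the same two paths. An edge of $R$ is \emph{spare} if it is neither in $G$ nor an own edge.

\begin{lemma}\label{lem:spare}
There are at most $7w$ spare edges.
\end{lemma}

\begin{proof}
Every triangle of $R$ lies directly above or directly below its middle vertex in the $x$-order. A point has one triangle above it unless it is on the upper path, and one below it unless it is on the lower path. So there are at most $2m-|B|$ triangles, and by Euler's formula at most $3m-|B|$ edges. At least $2m-3w$ of these are in $G$, and at least $m-|B|-4w$ others are own edges.
\end{proof}

\subsection{Recovering the Admissible Pair}

\begin{proposition}\label{prop:decode}
Every ribbon arises from at most $2^m e^{O(\Lambda(w,m))}$ admissible pairs.
\end{proposition}

\begin{proof}
Fix $R$. We first specify the spare edges and the set of non-core points outside $B$. For every core point incident to a spare edge, we also specify its kind, its sign, and its own edge. By Lemma~\ref{lem:spare}, there are $e^{O(\Lambda(w,m))}$ possibilities for all of this. Next, we specify the sign of each non-core point, with two possibilities each.

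Now go through the core points from right to left. At each point $p$ we determine its kind, its sign, and $e_p$. If $p$ is reflex, we then delete $e_p$ from the current graph. Once all own edges are known, so is $G$. It therefore suffices to show that there are at most two possibilities at each core point $p$ that is not incident to a spare edge.

Suppose that such a point $p$ is reflex. Then its edges in the current graph are exactly those that it had just after $e_p$ was added. So $p$ has no reflex angle, deleting $e_p$ creates one, and edges remain on both sides of $p$. The direction of that angle gives $\eps_p$. Consequently, $e_p$ determines the sign of a reflex point, and by Lemma~\ref{lem:two} there are at most two candidates for it. A hanging point always has sign $-$.

Let $F$ be the graph of the falling edges of $R$ that are not spare. It is known from the start. As $G$ consists of rising edges, every edge of $F$ is the own edge of exactly one of its endpoints. We distinguish two cases.

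\begin{itemize}
\item \emph{The component of $p$ in $F$ contains no non-core point.} Then $p$ is not capped. Otherwise, by Lemma~\ref{lem:capped}, following own edges would lead from $p$ leftwards through capped points until it reached a non-core point.

If some edge of $F$ leaves $p$ to the right and is not the own edge of its right endpoint, which has already been processed, then this edge is $e_p$. The two possibilities are that $p$ is hanging and that $p$ is reflex. If there is no such edge, then $p$ is not hanging. So it is reflex, with at most two candidates for $e_p$.

\item \emph{The component of $p$ in $F$ contains a non-core point.} The component has at most as many edges as core points. So it is a tree with exactly one non-core point, and $e_p$ must be the first edge on the path from $p$ to that point. If $e_p$ lies to the right of $p$, the two possibilities are again hanging and reflex.

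Suppose that $e_p$ lies to the left, so that $p$ is capped or reflex. If $p$ is the left endpoint of the own edge of a capped core point, then $p$ is capped by Lemma~\ref{lem:capped}, and the two possibilities are the two signs.

Otherwise, we claim that $p$ cannot be capped with $\eps_p=-$. If it were, then $\delta_p\ge1$, and so a falling edge of $H$ would leave $p$ to the right. This edge is not spare and is not $e_p$, so it is the own edge of its right endpoint. An own edge that belongs to $H$ and lies to the left of its owner has a capped owner, which we have excluded. The two remaining possibilities are that $p$ is reflex, and that $p$ is capped with $\eps_p=+$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ribbons}]
By Lemma~\ref{lem:admissible} and Proposition~\ref{prop:decode}, the construction gives at least $\Pi e^{-O(\Lambda(w,m))}$ distinct ribbons. Each has at most $w$ falling edges on either path. Now apply \eqref{eq:Pi}.
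\end{proof}

\section{From Ribbons to Triangulations}\label{sec:glue}

Consider a set $P$ whose hull is a triangle $aa'v$ and which has $k$ interior points, with $k$ large. Apply a projective transformation that sends $a$ to $(0,0)$, $a'$ to $(1,0)$, and $v$ to the point at infinity in the upward direction. The interior points then lie in the half-strip $0<x<1$, $y>0$, and edges to $v$ become upward vertical rays. The interior points have distinct $x$-coordinates. After a small perturbation, which does not change the triangulations, they have distinct $y$-coordinates too.

\subsection{Cells}

For a point set $Q$, let $f(Q)$ and $g(Q)$ be the sizes of its largest falling and its largest rising subset. Put $w(Q)=\min(f(Q),g(Q))$. The \emph{box} of $Q$ is the smallest axis-parallel rectangle that contains it.

\begin{lemma}\label{lem:cells}
The interior points can be partitioned into \emph{cells} with pairwise disjoint boxes such that the sum of $w(Q)$ over all cells $Q$ is $O(k\log\log k/\log k)$.
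\end{lemma}

\begin{proof}
Let $s=\lceil\log k\rceil$ and $J=\lfloor\log k/(4\log s)\rfloor$. Level $0$ has one cell with all $k$ points. To pass to the next level, cut each cell $Q$ into $s$ columns and $s$ rows with at most $\lceil|Q|/s\rceil$ points each, and keep the non-empty grid cells. Levels $0,\dots,J$ have at most $s^{2J}\le\sqrt k$ cells each.

The sum of $f+g$ over the cells of a level never decreases from one level to the next, and it is at most $2k$. So there is a level $j<J$ after which it increases by at most $2k/J$. We use the cells of level $j+1$.

Let $Q$ be a cell of level $j$, with a largest falling subset $X$ and a largest rising subset $Y$. Each of its subcells $Q'$ satisfies
\[
w(Q')\le\big(f(Q')-|X\cap Q'|\big)+\big(g(Q')-|Y\cap Q'|\big)+\min\big(|X\cap Q'|,|Y\cap Q'|\big).
\]
Summed over all $Q$ and $Q'$, the first two terms give the increase of $f+g$, which is at most $2k/J$. The last term vanishes unless $Q'$ meets both $X$ and $Y$. Two such subcells must share a row or a column, since otherwise they would span only rising or only falling edges. Hence, all of them lie in a single row or a single column, and they contribute at most $\lceil|Q|/s\rceil$. The total is at most $2k/J+k/s+\sqrt k$.
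\end{proof}

In each cell $Q$, we apply Theorem~\ref{thm:ribbons} if $f(Q)\le g(Q)$, and its mirror image otherwise. This gives a family of at least $4^{|Q|}e^{-O(\Lambda(w(Q),|Q|))}$ ribbons. On either path of such a ribbon, at most $w(Q)$ edges have the exceptional slope, which is falling in the first case and rising in the second. We call these edges \emph{breaks}. Removing them splits the two paths into \emph{runs}, each of which is entirely rising or entirely falling.

\subsection{Gluing}

Choose one ribbon from the family of each cell. Together with the edge $aa'$, they form a crossing-free graph $\Gamma$. We extend $\Gamma$ by attaching an edge, called an \emph{anchor}, to every inner vertex of every run.

Let $p$ be an inner vertex of a run on a lower path, and let $e$ be the first edge of $\Gamma$ vertically below $p$. This edge is either $aa'$ or belongs to another cell. As the boxes are disjoint, both endpoints of $e$ are lower than $p$. We say that a point \emph{lies over} $e$ if it is an endpoint of $e$, or if $e$ is the first edge vertically below it. Go from $p$ in the horizontal direction in which its run ascends. Let $z$ be the first point over $e$ that is lower than $p$. The anchor of $p$ is the segment $pz$, and its \emph{shadow} is the region vertically between $pz$ and $e$.

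For a run on an upper path, we use the same definition upside down. If there is no edge above $p$, then its anchor is the ray $pv$.

\begin{lemma}\label{lem:anchors}
The graph $\Gamma$ together with all anchors is crossing-free.
\end{lemma}

\begin{proof}
Consider a downward anchor $pz$ as above. By the choice of $z$,
\begin{equation}\label{eq:higher}
\text{every point over $e$ strictly between $p$ and $z$ in the $x$-order is higher than both.}
\end{equation}
Between two consecutive points over $e$, the next edge above $e$ does not change, if there is one. At each of the two points, it is at least as high as that point. By \eqref{eq:higher}, it therefore stays above $pz$. It cannot equal $pz$, because the run ascends from $p$. So $pz$ crosses no edge of $\Gamma$, and in the interior of its $x$-range its shadow meets no point and no edge other than $e$. The same holds for upward anchors.

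Suppose that two anchors $\sigma$ and $\sigma'$, neither of them a ray, cross at a point $o$. Walk from $o$ to the side on which $\sigma$ is above $\sigma'$, until one of the two ends. The endpoint $q$ that we reach lies strictly inside the $x$-range of the other anchor. If $\sigma$ is a downward anchor, then $q$ is not an endpoint of $\sigma'$, since it would lie in the shadow of $\sigma$. Likewise, if $\sigma'$ is an upward anchor, then $q$ is not an endpoint of $\sigma$. Hence, a downward anchor cannot cross an upward one.

If both anchors are downward, then they have the same edge $e$, namely the first edge below $o$. Now $q$ is an endpoint of $\sigma$ and lies over $e$. By \eqref{eq:higher}, it is higher than both endpoints of $\sigma'$. Walking to the other side gives an endpoint of $\sigma'$ that is higher than both endpoints of $\sigma$, a contradiction. The case of two upward anchors is symmetric.

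Finally, let $p$ be a point with no edge of $\Gamma$ above it. A downward anchor passing above $p$ would have $p$ in its shadow. An upward anchor passing above $p$ would have its edge $e$ above $p$. So no anchor crosses the ray $pv$.
\end{proof}

We extend this graph arbitrarily to a triangulation $T$ of $P$.

\begin{lemma}\label{lem:recover}
The chosen ribbons are determined by $T$, the set of breaks on upper paths, and the set of breaks on lower paths.
\end{lemma}

\begin{proof}
We trace the lower path of a cell $Q$, starting from its leftmost point. Suppose that we have reached $p$. If the next edge is a break, we know it. Otherwise, we know the right end $q$ of the current run, since it is the start of the next break or the rightmost point of $Q$. Consider the edges of $T$ from $p$ to points of $Q$ that are right of $p$ and not right of $q$. We claim that the one of smallest slope is the next edge of the path.

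Suppose that one of them has a smaller slope than the path edge. It starts below the run and cannot cross it, and no point of $Q$ is below the run. So it ends at a later vertex of the run and passes below an inner vertex $p'$. The region between this edge and the run lies in the box of $Q$, and hence has no point of $P$ in its interior. The anchor of $p'$ enters this region. It ends at a point lower than $p'$, on the side where all vertices of the run are higher than $p'$. It must therefore cross the edge, a contradiction.

The upper path is traced in the same way. The ribbon is the part of $T$ between the two paths.
\end{proof}

\begin{proposition}\label{prop:triangle}
Let $\eta(k)=(\log\log k)^2/\log k$. For large $k$, a set $P$ in general position with a triangular hull and $k$ interior points has at least $4^ke^{-O(k\eta(k))}$ triangulations.
\end{proposition}

\begin{proof}
Let $W$ be the sum of $w(Q)$ over all cells. The ribbons can be chosen in at least $4^ke^{-O(\Lambda(W,k))}$ ways. There are at most $2W$ breaks among the $O(k)$ edges of $T$. By Lemma~\ref{lem:recover}, each triangulation therefore arises from at most $e^{O(\Lambda(W,k))}$ choices. Lemma~\ref{lem:cells} gives $\Lambda(W,k)=O(k\eta(k))$.
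\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and its Corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By enlarging $c$, we may assume that $t$ is large. Cut the hull into $h-2$ triangles by diagonals. The triangles can be triangulated independently. Those with fewer than $\sqrt t$ interior points contain at most $h\sqrt t=n/\sqrt t$ interior points in total, and we fix one triangulation for each of them. Every other triangle has some number $k\ge\sqrt t$ of interior points, and by Proposition~\ref{prop:triangle} it has at least $4^ke^{-O(k\eta(t))}$ triangulations. Hence,
\[
\tr(P)\ge 4^{\,n-n/t-n/\sqrt t}\,e^{-O(n\eta(t))}=4^ne^{-O(n\eta(t))}.\qedhere
\]
\end{proof}

The same proof shows more. Any crossing-free set of $o(n)$ edges that includes the hull edges is contained in $4^{n-o(n)}$ triangulations or more. To see this, extend it to a triangulation of its endpoints, and use the resulting $o(n)$ triangles.

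\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The lower bound is Theorem~\ref{thm:main}. For the upper bound, take a convex $h$-gon. Place $n-h$ points inside it, on a very flat circular arc that joins the endpoints of one side. The $n-h+1$ edges along the arc are crossed by no other edge, so they occur in every triangulation. The convex polygon between the arc and the side has $C_{n-h}$ triangulations.

On the other side of the arc, each of its edges forms a triangle with one of the other $h-2$ hull vertices. These vertices appear in their order along the hull, which leaves at most $\binom nh$ choices. What remains to be triangulated is a collection of polygons with $O(h)$ vertices in total. So the set has at most $C_{n-h}\binom nh2^{O(h)}=4^{n+o(n)}$ triangulations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dc}]
Choose $\kappa\le1/16$ so that $4e^{-c\eta(t)}\ge3.99$ for all $t\ge1/\kappa$, and apply Theorem~\ref{thm:main}. The remaining claims follow because the double circle has only $O(3.47^n)$ triangulations.
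\end{proof}

\end{document}
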